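\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Cantor}{2^{\N}}
\newcommand{\Ezero}{\mathbb{E}_0}
\newcommand{\SL}{\mathrm{SL}_2}
\newcommand{\acts}{\curvearrowright}
\newcommand{\leT}{\le_T}
\newcommand{\eqT}{\equiv_T}
\newcommand{\eqa}{\equiv_{<\alpha}}
\newcommand{\Etorus}{E_{\T^2}}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{introtheorem}{Theorem}

\begin{document}

\title[Treeability and the Turing degrees]{Treeable equivalence
relations and the Turing degrees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the treeable equivalence relation induced by
$\SL(\Z) \acts \T^2$ is not Borel reducible to Turing equivalence on
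any set of positive measure, although some non-hyperfinite treeable
relations are Borel reducible to Turing equivalence. We also rule out
a classification of torsion-free abelian groups of rank two by Turing
degrees, and determine which of the equivalence relations obtained by
iterating the Turing jump are universal, confirming the answer
predicted by a conjecture of Marks.
\end{abstract}

\maketitle

\part*{Introduction}

Dougherty and Kechris \cite{DK} asked for the position of Turing
equivalence, $\eqT$, among the countable Borel equivalence relations.
The classical results on this question say that it is complicated: it
is neither hyperfinite \cite{SS} nor treeable \cite{JKL}. Much less is
known about what lies below it, that is, about which classification
problems admit Turing degrees as complete invariants.

Every hyperfinite relation is Borel reducible to $\eqT$, and Kechris
conjectured that every countable Borel equivalence relation is.
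Montalb\'an, Reimann, and Slaman showed that this cannot be witnessed
by uniform reductions (see \cite{MSS}), and Steifer \cite{Steifer} has
now refuted the conjecture. The relation that he excludes is the
disjoint union of two copies of $\eqT$, and so is at least as
complicated as $\eqT$ itself. This leaves the problem open for simple
relations. The first natural class beyond the hyperfinite relations is
that of the treeable ones, and we know of no non-hyperfinite treeable
relation whose reducibility to $\eqT$ has been decided in the
literature, in either direction.

Our first goal is to settle whether all, some, or none of the
non-hyperfinite treeable relations are reducible to $\eqT$. The answer
is some but not all, and it remains so when null sets may be discarded.

A related problem concerns coarser notions of degree. Slaman and Steel
proved that arithmetic equivalence is universal (see \cite{MSS}). Marks
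\cite{Marks} considered the transfinite family of relations that begins
with Turing and arithmetic equivalence, and found exactly which of them
are universal by way of uniform reductions. His conjecture that
universality implies uniform universality predicts that the others are
not universal at all. Steifer's theorem verifies this for the first
member of the family.

Our second goal is to verify it for the whole family.

The negative results come from the projective rigidity of Conley and
Miller \cite{CM}. They observed that if two maps into $\R^2$ are
equivariant for the same cocycle into $\Z^2 \rtimes \SL(\Z)$, then
their difference is moved by the linear parts alone, and they deduced
that the cocycle essentially determines the map. Approximating cocycles
from a countable family, they obtained the separability of spaces of
homomorphisms into the orbit equivalence relation of
$\SL(\Z) \acts \T^2$. We apply this idea to the \emph{inverse} of a
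homomorphism out of that relation, and show that a finite approximation
of the cocycle suffices to \emph{compute} the inverse. The errors of the
approximation are controlled by majority votes on an expander, a
technique brought to this subject in \cite{Steifer}.

\section*{Basic notions}

Suppose that $E$ and $F$ are countable Borel equivalence relations on
standard Borel spaces $X$ and $Y$. A map $\phi \colon X \to Y$ is a
\emph{homomorphism} if $x \mathrel{E} x' \Rightarrow \phi(x)
\mathrel{F} \phi(x')$, and a \emph{reduction} if the converse holds as
well. We call $E$ \emph{measure reducible} to $F$ if every Borel
probability measure on $X$ has a conull Borel set on which $E$ is Borel
reducible to $F$. We call $E$ \emph{treeable} if its classes are the
components of an acyclic Borel graph.

The relation $F$ is \emph{universal} if all countable Borel equivalence
relations are Borel reducible to it, \emph{measure universal} if they
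are all measure reducible to it, and \emph{weakly universal} if they all
have countable-to-one Borel homomorphisms to it. Turing equivalence is
weakly universal (see \cite{ThomasMC}).

For an additively indecomposable computable ordinal $\alpha$, define
\[
  y \eqa z \iff \exists \beta < \alpha \
  (y \leT z^{(\beta)} \text{ and } z \leT y^{(\beta)}),
\]
where $y^{(\beta)}$ is the $\beta$th Turing jump of $y \in \Cantor$.
The cases $\alpha = 1$ and $\alpha = \omega$ are Turing and arithmetic
equivalence. We say that $\alpha$ is \emph{closed} if
$\beta \cdot \omega < \alpha$ for all $\beta < \alpha$. The first two
closed ordinals are $1$ and $\omega^\omega$. A reader interested only in
$\eqT$ may take $\alpha = 1$ and ignore all jumps.

We identify $\T^2$ with $[0,1)^2$, and the latter with a subset of
$\Cantor$ by interleaving binary expansions. It carries Lebesgue
measure, and $\Etorus$ denotes the orbit equivalence relation of
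$\SL(\Z) \acts \T^2$.

\section*{Treeability}

The relation $\Etorus$ is treeable \cite[Proposition 3.5]{JKL}.

\begin{introtheorem} \label{intro:torus}
There is no Borel set of positive measure on which $\Etorus$ is Borel
reducible to $\eqT$.
\end{introtheorem}

In particular, Turing equivalence is incomparable with the universal
treeable relation. It also fails to be measure universal, unlike
recursive isomorphism \cite{Marks}.

Steifer proves that the range of a countable-to-one Borel homomorphism
from $\eqT$ to itself meets every cone, and then applies Borel
determinacy. It seems likely that this can be adapted to exclude Borel
reductions of the universal treeable relation. However, the
corresponding statement about ranges is false in the setting of Theorem
\ref{intro:torus}, since the inclusion of $\T^2$ in $\Cantor$ is an
injective homomorphism under which almost every point avoids any given
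non-trivial cone. Our proof uses neither cones nor determinacy.

Non-amenability alone is not an obstruction.

\begin{introtheorem} \label{intro:positive}
There is a free Borel action of the free group of rank two, with an
invariant Borel probability measure, whose orbit equivalence relation is
measure reducible to every weakly universal countable Borel equivalence
relation.
\end{introtheorem}

Restricting to a conull set yields a non-hyperfinite treeable relation
which is Borel reducible to $\eqT$.

\section*{Rigidity}

Theorem \ref{intro:torus} is a consequence of the following.

\begin{introtheorem} \label{intro:rigidity}
Suppose that $\phi$ is a countable-to-one Borel homomorphism from
$\Etorus$ to $\eqT$. Then there is a conull Borel set
$C \subseteq \T^2$ such that $x \leT \phi(x)$ and
$\phi(x') \leT \phi(x) \oplus x'$ for all $x, x' \in C$.
\end{introtheorem}

Thus invariance under two matrices forces $\phi$ to preserve all of
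Turing reducibility on a conull set. Whereas the decoder in
\cite{Steifer} recovers a parameter that was built into the dynamics,
here we recover both the point $x$ and the function $\phi$ from the
single real $\phi(x)$.

\section*{Abelian groups}

The method also applies to a classical classification problem, whose
complexity is known to increase with the rank \cite{ThomasTFA}.

\begin{introtheorem} \label{intro:groups}
Suppose that $n$ is a positive integer. Then isomorphism of torsion-free
abelian groups of rank $n$ is Borel reducible to $\eqT$ if and only if
$n = 1$.
\end{introtheorem}

\section*{Jumps}

In the following, the implication $(1) \Rightarrow (2)$ is from
\cite{Marks}, and the failure of (2) for $\alpha = 1$ is from
\cite{Steifer}.

\begin{introtheorem} \label{intro:jumps}
Suppose that $\alpha$ is an additively indecomposable computable
ordinal. Then the following are equivalent:
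\begin{enumerate}
\item There exists $\beta < \alpha$ with $\beta \cdot \omega = \alpha$.
\item The relation $\eqa$ is universal.
\item The relation $\eqa$ is measure universal.
\item The relation $\Etorus$ is measure reducible to $\eqa$.
\end{enumerate}
\end{introtheorem}

Taking $\alpha = \omega^\omega$, one sees that an increasing union of
universal relations need not be universal, or even measure universal.
The analog for uniform universality appears in \cite{Marks}.

\section*{Bases}

Hjorth asked whether weak universality implies universality (see
\cite{MSS}), and Steifer's theorem shows that it does not. One might
still hope for a short list of weakly universal relations lying below
all of the others. Call a family of weakly universal relations a
\emph{basis} if every weakly universal relation has a member of the
family measure reducible to it.

\begin{introtheorem} \label{intro:bases}
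Every basis for the weakly universal countable Borel equivalence
relations has cardinality at least $2^{\aleph_0}$.
\end{introtheorem}

\section*{Limitations}

We do not characterize the treeable relations that are reducible to
$\eqT$. For instance, we do not know whether a Bernoulli shift of a
non-abelian free group is reducible to $\eqT$ on a conull set. Nor do we
address Marks's conjecture beyond the prediction confirmed by Theorem
\ref{intro:jumps}.

\part{Preliminaries}

This part collects the known facts that we need. Our reference for
descriptive set theory is \cite{Kechris}.

\section{Computability} \label{computability}

We write $\sqsubseteq$ for the initial segment relation. A
\emph{functional} is a computable $\sqsubseteq$-monotone map
$\Theta \colon 2^{<\N} \to 2^{<\N}$. For $y \in \Cantor$, we set
$\Theta(y) = \bigcup_n \Theta(y \upharpoonright n)$, which is a finite
or infinite sequence. Fix a uniformly computable sequence
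$(\Theta_e)_{e \in \N}$ of functionals such that $z \leT y$ if and only
if $\Theta_e(y) = z$ for some $e$.

A \emph{table} is a function on $\Cantor$ which, for some $m$, depends
only on the first $m$ digits of its argument. Tables with values in a
countable set are finite objects, and can be built into algorithms.

\begin{proposition} \label{tables}
Suppose that $\nu$ is a Borel probability measure on $\Cantor$,
$A \subseteq \Cantor$ is Borel, $f$ is a Borel function from $A$ to a
non-empty countable set $I$, and $\epsilon > 0$. Then there is a table
$g \colon \Cantor \to I$ such that
$\nu(\{y \in A \mid f(y) \neq g(y)\}) < \epsilon$.
\end{proposition}

\begin{proof}
By regularity, there are finitely many disjoint compact subsets of $A$,
on each of which $f$ is constant, that cover $A$ up to measure less than
$\epsilon$. Separate them by a clopen partition.
\end{proof}

We call a probability measure on $\Cantor$ \emph{computable} if the
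measures of cylinders are rational and can be computed from their stems.

\begin{theorem}[de Leeuw--Moore--Shannon--Shapiro, Sacks] \label{sacks}
Suppose that $\mu$ is a computable probability measure on $\Cantor$,
$a, b \in \Cantor$, and $\mu(\{z \mid a \leT b \oplus z\}) > 0$. Then
$a \leT b$.
\end{theorem}

\begin{proof}
We recall the argument (see \cite{Sacks}). For some $e$, the set of $z$
with $\Theta_e(b \oplus z) = a$ has positive measure, and hence occupies
more than half of some cylinder of positive measure. Then
$a \upharpoonright n$ is the unique $\sigma \in 2^n$ such that
$\sigma \sqsubseteq \Theta_e(b \oplus z)$ on more than half of this
cylinder, and $b$ can search for it.
\end{proof}

The maps $y \mapsto y^{(\beta)}$ are Borel and preserve $\leT$, and they
satisfy $y \leT y^{(\beta)}$ and
$(y^{(\beta)})^{(\gamma)} \eqT y^{(\beta + \gamma)}$. In particular, they
are countable-to-one. These are the only properties of jumps used in our
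non-reducibility proofs, which therefore also apply to non-computable
ordinals when jumps are taken relative to a fixed real coding the
ordinal.

\begin{theorem}[Slaman--Steel, Marks] \label{marks}
Suppose that $\alpha = \beta \cdot \omega$ for some non-zero computable
ordinal $\beta$. Then $\eqa$ is universal.
\end{theorem}

\begin{proof}
See \cite[\S2]{MSS} for $\alpha = \omega$, and part (4) of the
classification theorem in \cite[\S1.1]{Marks} for the general case.
\end{proof}

\section{Equivalence relations and actions} \label{actions}

We use two standard theorems throughout. By the Lusin--Novikov theorem
\cite[Theorem 18.10]{Kechris}, a Borel set with countable vertical
sections is a countable union of graphs of Borel partial functions. By
the Feldman--Moore theorem \cite{FM}, a countable Borel equivalence
relation is a countable union of graphs of Borel automorphisms.

\begin{proposition} \label{free}
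Suppose that a non-abelian countable free group acts freely, in a Borel
fashion, and preserves a Borel probability measure. Then the orbit
equivalence relation is treeable and not hyperfinite.
\end{proposition}

\begin{proof}
See \cite[\S\S2--3]{JKL}.
\end{proof}

A \emph{system} is a Borel action $\Gamma \acts (X, \mu)$ of a countable
group on a Borel set $X \subseteq \Cantor$, preserving a Borel
probability measure $\mu$ on $X$. It is \emph{computable} if $\mu$ is
computable and each element of $\Gamma$ agrees almost everywhere with a
functional. It has \emph{spectral gap} if there are a finite set
$Q \subseteq \Gamma$ and $\delta > 0$ such that
$\max_{\gamma \in Q} \|f \circ \gamma - f\|_2 \ge \delta \|f\|_2$ for
all $f$ in the space $L^2_0(\mu)$ of functions of mean zero. This
implies ergodicity.

We view the compact group $\SL(\Z_2)$ as a subset of $\Cantor$ by
interleaving the $2$-adic digits of the four entries, and equip it with
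Haar measure.

\begin{proposition} \label{examples}
The action $\SL(\Z) \acts \T^2$ and the left translation action
$\SL(\Z) \acts \SL(\Z_2)$ are computable systems with spectral gap.
\end{proposition}

\begin{proof}
In the first case, the digits of $\gamma \cdot x$ can be computed from
those of $x$ whenever neither coordinate of $\gamma \cdot x$ is a dyadic
rational. The Fourier transform identifies $L^2_0$ with
$\ell^2(\Z^2 \setminus \{0\})$, which has no almost invariant vectors
because $\SL(\Z)$ is non-amenable and the stabilizers are cyclic. In the
second case, computability is clear from arithmetic modulo $2^n$, and
spectral gap is a consequence of Selberg's theorem (see
\cite[Chapter 4]{Lubotzky}).
\end{proof}

\part{Tools}

We now show how to extract information from a single value of a
homomorphism. The combinatorics needed to tolerate errors is in
\S\ref{cores}. In \S\ref{rigidity}, we recover a point of the torus from
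its image. In \S\ref{separability}, we recover the homomorphism itself
from a point together with its image.

\section{Cores} \label{cores}

Fix a system $\Gamma \acts (X, \mu)$. For a non-empty finite multiset
$S$ of elements of $\Gamma$, define
\[
  P_S f(x) = \frac{1}{|S|} \sum_{s \in S} f(s \cdot x).
\]
All proportions of $S$ are counted with multiplicity. We call $S$ a
\emph{sampler} if $P_S$ has norm at most $1/32$ on $L^2_0(\mu)$. Every
system with spectral gap has a sampler: by uniform convexity,
$P_{Q \cup \{1\}}$ has norm less than one on $L^2_0(\mu)$, and its
powers are again of the form $P_S$.

Fix a sampler $S$. Every Borel set $A \subseteq X$ satisfies
\begin{equation} \label{variance}
  \|P_S 1_A - \mu(A)\|_2^2 \le \mu(A) / 1024.
\end{equation}
Set $N(A) = \{x \in X \mid P_S 1_A(x) \ge 1/8\}$, and let $N^k$ be the
$k$th iterate of this operation.

\begin{proposition} \label{shrink}
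Suppose that $A \subseteq X$ is Borel and $\mu(A) \le 1/16$. Then
$\mu(N^k(A)) \le 2^{-k} \mu(A)$ for all $k \in \N$.
\end{proposition}

\begin{proof}
On $N(A)$, we have $P_S 1_A - \mu(A) \ge 1/16$. So \eqref{variance} and
Chebyshev's inequality give $\mu(N(A)) \le \mu(A)/4$. Now iterate.
\end{proof}

A \emph{core} is a Borel set $B \subseteq X$ such that $P_S 1_B > 7/8$
at every point of $B$. The next construction is familiar from
fault-tolerant computation \cite{Upfal}, and a similar estimate is used
in \cite[\S3.2]{Steifer}.

\begin{proposition} \label{core}
Suppose that $U \subseteq X$ is Borel and
$\mu(U) \le \epsilon \le 1/32$. Then there is a core $B$, disjoint from
$U$, with $\mu(B) \ge 1 - 2\epsilon$.
\end{proposition}

\begin{proof}
The sets given by $U_0 = U$ and $U_{k+1} = U \cup N(U_k)$ increase, and
Proposition \ref{shrink} inductively gives $\mu(U_k) \le 2\epsilon$. As
$S$ is finite, their union $V$ satisfies $N(V) \subseteq V$. Set
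$B = X \setminus V$.
\end{proof}

For a word $w = (s_1, \ldots, s_k)$ in the alphabet $S$, put
$w \cdot x = s_k \cdots s_1 \cdot x$, and let $ws$ denote the result of
appending the letter $s$. We say that $w$ is \emph{$(B, x)$-safe} if
$v \cdot x \in B$ for all $v \sqsubseteq w$. A \emph{wide tree of height
$k$} is a non-empty set $T \subseteq S^{\le k}$, closed under initial
segments, such that for each $w \in T$ of length less than $k$, more
than three quarters of the $s \in S$ satisfy $ws \in T$. Its
\emph{leaves} are its words of length $k$. Any two wide trees of the
same height have a common leaf.

\begin{proposition} \label{trees}
Suppose that $B$ is a core, $A \subseteq X$ is Borel, and $k \in \N$.
\begin{enumerate}
\item If $x \in B \setminus N^{k+1}(A)$, then
$s \cdot x \in B \setminus N^k(A)$ for more than three quarters of the
$s \in S$.
\item If $x \in B \setminus N^k(A)$, then there is a wide tree of height
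$k$ whose leaves $w$ are $(B, x)$-safe and satisfy $w \cdot x \notin A$.
\end{enumerate}
\end{proposition}

\begin{proof}
In (1), each of the conditions $s \cdot x \notin B$ and
$s \cdot x \in N^k(A)$ holds for fewer than one eighth of the $s$. Part
(2) follows from (1) by induction on $k$.
\end{proof}

We say that a Borel map $\phi \colon X \to \Cantor$ is
\emph{$\alpha$-invariant} if $\phi(\gamma \cdot x) \eqa \phi(x)$ for all
$\gamma \in \Gamma$ and almost all $x$. We say that it is
\emph{$(S, \epsilon)$-invariant} if
\[
  \mu(\{x \in X \mid \exists s \in S \
  \phi(s \cdot x) \not\eqT \phi(x)\}) < \epsilon.
\]
Whenever we use the latter notion, $\epsilon$ is a rational number in
$(0, 1/32]$.

\begin{proposition} \label{jumping}
Suppose that $\alpha$ is closed, $\phi$ is $\alpha$-invariant, and
$\epsilon \in (0, 1/32]$ is rational. Then there exists $\beta < \alpha$
for which $x \mapsto \phi(x)^{(\beta)}$ is $(S, \epsilon)$-invariant.
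\end{proposition}

\begin{proof}
As $\alpha$ is countable, there exists $\delta < \alpha$ such that, off
a set of measure less than $\epsilon$, we have
$\phi(s \cdot x) \leT \phi(x)^{(\delta)}$ and
$\phi(x) \leT \phi(s \cdot x)^{(\delta)}$ for all $s \in S$. Put
$\beta = \delta \cdot \omega$, apply the $\beta$th jump to both
inequalities, and note that $\delta + \beta = \beta$.
\end{proof}

\section{Effective rigidity} \label{rigidity}

In this section, the system is $\SL(\Z) \acts \T^2$, and $\R^2$ has the
supremum norm. Conley and Miller control the difference of two
equivariant maps through its direction. To obtain a rate of convergence,
we keep track of its length.

\begin{proposition} \label{expanding}
There is a sampler $S$ such that for every $v \in \R^2$, at least seven
eighths of the $s \in S$ satisfy $\|sv\| \ge 2\|v\|$.
\end{proposition}

\begin{proof}
Fix a sampler $S_0$ and an integer $L$ with
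$L/16 - 1 \ge 2 \max_{s \in S_0} \|s^{-1}\|$. For $0 \le j < 8$, define
$t_j \in \SL(\Z)$ by
\[
  t_j(a, b) = (a + L(ja + b), ja + b).
\]
Suppose that $v = (a, b)$ has norm one. If $|ja + b| < 1/16$ for two
values of $j$, then $|a| < 1/8$ and $|b| < 1/16 + 7/8$, which is absurd.
So $\|t_j v\| \ge L/16 - 1$ for at least seven values of $j$, and for
these we have $\|s t_j v\| \ge 2$ for all $s \in S_0$.

Let $S$ be the multiset of all products $s t_j$. Then $P_S f$ is an
average of the functions $(P_{S_0} f) \circ t_j$, so $S$ is a sampler.
\end{proof}

\begin{proposition} \label{decode}
Suppose that $S$ is as in Proposition \ref{expanding}, and
$\phi \colon \T^2 \to \Cantor$ is countable-to-one and
$(S, \epsilon)$-invariant. Then $x \leT \phi(x)$ on a set of measure at
least $1 - 2\epsilon$.
\end{proposition}

\begin{proof}
The Lusin--Novikov theorem gives a Borel map $n \colon \T^2 \to \N$ on
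whose fibers $\phi$ is injective. Prefixing $\phi(x)$ with $0^{n(x)}1$
does not change its degree, so, as in \cite{Steifer}, we can assume that
$\phi$ is injective.

For $s \in S$ and $x \in [0,1)^2$, let
$\rho_s(x) \in \Z^2 \rtimes \SL(\Z)$ be the unique affine map with
linear part $s$ that sends $x$ into $[0,1)^2$. Apply Proposition
\ref{tables}, for the push-forward of Lebesgue measure through $\phi$,
to $\rho_s \circ \phi^{-1}$ and to the function sending $\phi(x)$ to the
least index of a reduction of $\phi(s \cdot x)$ to $\phi(x)$, where
there is one. Together with Proposition \ref{core}, this yields tables
$e_s$ and $r_s$, and a core $B$ of measure at least $1 - 2\epsilon$,
such that
\[
  \Theta_{e_s(\phi(x))}(\phi(x)) = \phi(s \cdot x)
  \quad \text{and} \quad r_s(\phi(x)) = \rho_s(x)
\]
for all $s \in S$ and $x \in B$. Fix $m$ such that these tables read
only $m$ digits, and fix $x \in B$.

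We define finite or infinite sequences $y_w$ and affine maps $g_w$ by
recursion. Set $y_\emptyset = \phi(x)$ and $g_\emptyset = \mathrm{id}$.
If $y_w$ is defined and has length at least $m$, then set
\[
  y_{ws} = \Theta_{e_s(y_w)}(y_w) \quad \text{and} \quad
  g_{ws} = r_s(y_w) \circ g_w.
\]
Otherwise, leave these undefined. The partial function $w \mapsto g_w$
is computable relative to $\phi(x)$. By induction, if $w$ is
$(B, x)$-safe, then $y_w = \phi(w \cdot x)$ and
$g_w(x) = w \cdot x \in [0,1)^2$.

A \emph{$k$-certificate} consists of a point $q \in \Q^2$ and a wide
tree $T$ of height $k$ such that $g_w$ is defined and
$g_w(q) \in (-1, 2)^2$ for every leaf $w$ of $T$. Certificates exist,
since the safe words of length at most $k$ form a wide tree, and any $q$
sufficiently close to $x$ works for it. Hence $\phi(x)$ can find a
$k$-certificate by search, uniformly in $k$.

\begin{lemma}
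If $(q, T)$ is a $k$-certificate, then $\|q - x\| < 2^{1-k}$.
\end{lemma}

\begin{proof}
For safe $w$, put $v_w = g_w(q) - g_w(x)$. The translation parts cancel,
so $v_{ws} = s v_w$ whenever $ws$ is safe. If $w \in T$ is safe and has
length less than $k$, then $ws$ is safe and in $T$ for more than half of
the $s \in S$, and one of these satisfies $\|s v_w\| \ge 2\|v_w\|$. We
thereby reach a safe leaf $w$ of $T$ with $\|v_w\| \ge 2^k \|q - x\|$.
But $g_w(q) \in (-1, 2)^2$ and $g_w(x) \in [0,1)^2$, so $\|v_w\| < 2$.
\end{proof}

Thus $\phi(x)$ computes the coordinates of $x$ to any given precision,
and therefore computes their binary expansions.
\end{proof}

\begin{theorem} \label{point}
Suppose that $\alpha$ is closed and $\phi \colon \T^2 \to \Cantor$ is
countable-to-one and $\alpha$-invariant. Then for almost every $x$,
there exists $\beta < \alpha$ such that $x \leT \phi(x)^{(\beta)}$.
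\end{theorem}

\begin{proof}
Combine Propositions \ref{jumping} and \ref{decode}, and let $\epsilon$
tend to zero.
\end{proof}

\section{Effective separability} \label{separability}

Fix a computable system $\Gamma \acts (X, \mu)$, a sampler $S$, and an
$(S, \epsilon)$-invariant map $\phi$, which need not be
countable-to-one. By Propositions \ref{tables} and \ref{core}, there are
tables $e_s$ and $f_s$, and a core $B$ of measure at least
$1 - 2\epsilon$, such that
\begin{equation} \label{edges}
  \Theta_{e_s(x)}(\phi(x)) = \phi(s \cdot x) \quad \text{and} \quad
  \Theta_{f_s(x)}(\phi(s \cdot x)) = \phi(x)
\end{equation}
for all $s \in S$ and $x \in B$. Note that these tables read $x$ rather
than $\phi(x)$. Note also that a single algorithm computes $w \cdot x$
from $w$ and $x$, for almost every $x$.

A \emph{guess of length $u$} is a table $h \colon \Cantor \to 2^u$. Its
\emph{error set} is
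\[
  D(h) = \{x \in X \mid h(x) \not\sqsubseteq \phi(x)\}.
\]
A \emph{sketch} is a sequence $\mathbf{h} = (h_u)_{u \in \N}$ in which
$h_u$ is a guess of length $u$ with $\mu(D(h_u)) \le 1/16$. We regard it
as a real, by coding each table. We first use the left half of
\eqref{edges} to find a sketch.

\begin{proposition} \label{testing}
For almost every $x \in B$, there is a sketch computable from
$\phi(x) \oplus x$.
\end{proposition}

\begin{proof}
Define finite or infinite sequences by $y_\emptyset(x) = \phi(x)$ and
$y_{ws}(x) = \Theta_{e_s(w \cdot x)}(y_w(x))$. If $w$ is $(B, x)$-safe,
then $y_{ws}(x) = \phi(ws \cdot x)$ for all $s \in S$.

Fix a computable list $(h^i)_{i \in \N}$ in which every guess appears
infinitely often. Say that $w$ \emph{endorses $i$ at $x$} if
$h^i(ws \cdot x) \sqsubseteq y_{ws}(x)$ for at least $31/32$ of the
$s \in S$. Say that $x$ \emph{accepts} $i$ if there is a wide tree of
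height $i$ all of whose leaves endorse $i$ at $x$. For almost every $x$,
the set of $i$ that $x$ accepts is computably enumerable in
$\phi(x) \oplus x$.

\begin{lemma}
Suppose that $i \in \N$. Then the following hold for all $x \in B$
outside a set of measure at most $2^{-i}$:
\begin{enumerate}
\item If $\mu(D(h^i)) \le 1/512$, then $x$ accepts $i$.
\item If $\mu(D(h^i)) > 1/16$, then $x$ does not accept $i$.
\end{enumerate}
\end{lemma}

\begin{proof}
Set $D = D(h^i)$ and $A = \{x \in X \mid P_S 1_D(x) \le 1/32\}$. A
$(B, x)$-safe word $w$ endorses $i$ at $x$ if and only if
$w \cdot x \in A$.

If $\mu(D) \le 1/512$, then $\mu(X \setminus A) \le 1/16$ by Markov's
inequality. By Proposition \ref{trees}, every
$x \in B \setminus N^i(X \setminus A)$ accepts $i$.

If $\mu(D) > 1/16$, then $|P_S 1_D - \mu(D)| \ge \mu(D)/2$ on $A$, so
\eqref{variance} gives $\mu(A) \le 1/(256 \mu(D)) < 1/16$. For each
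$x \in B \setminus N^i(A)$, Proposition \ref{trees} provides a wide tree
of height $i$ with no endorsing leaf. As it shares a leaf with every
wide tree of that height, $x$ does not accept $i$.

In both cases, Proposition \ref{shrink} bounds the exceptional set.
\end{proof}

By the Borel--Cantelli lemma, for almost every $x \in B$ there exists
$i_0$ such that (1) and (2) hold for all $i \ge i_0$. Given $u$, search
for an $i \ge i_0$, accepted by $x$, for which $h^i$ has length $u$, and
put $h_u = h^i$. The search halts by (1) and Proposition \ref{tables},
and the resulting sequence is a sketch by (2).
\end{proof}

The error sets of a sketch may well cover almost every point infinitely
often. We use the right half of \eqref{edges} to turn most wrong answers
into right or incomplete ones.

\begin{proposition} \label{correcting}
Suppose that $\mathbf{h}$ is a sketch. Then
$\phi(x) \leT \mathbf{h} \oplus x$ on a set of measure at least
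$1 - 5\epsilon$.
\end{proposition}

\begin{proof}
Set $\tau_{u,0}(x) = h_u(x)$, and let $\tau_{u,k+1}(x)$ be the longest
string which is an initial segment of
$\Theta_{f_s(x)}(\tau_{u,k}(s \cdot x))$ for more than half of the
$s \in S$. This is well-defined, since any two majorities intersect. Set
$V_{u,k} = N^k(D(h_u))$, so that $\mu(V_{u,k}) \le 2^{-k}$.

\begin{lemma} \label{votes}
Suppose that $x \in B$ and $k, n \in \N$. Then
$\tau_{u,k}(x) \sqsubseteq \phi(x)$ for every $u$ such that
$x \notin V_{u,k}$, and $|\tau_{u,k}(x)| \ge n$ for all but finitely many
such $u$.
\end{lemma}

\begin{proof}
We use induction on $k$, the case $k = 0$ being immediate. Suppose that
$x \notin V_{u,k+1}$. By Proposition \ref{trees}, the multiset $S_u$ of
those $s$ with $s \cdot x \in B \setminus V_{u,k}$ is a majority of $S$.
For $s \in S_u$, the induction hypothesis and \eqref{edges} give
$\Theta_{f_s(x)}(\tau_{u,k}(s \cdot x)) \sqsubseteq \phi(x)$. As every
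majority meets $S_u$, it follows that
$\tau_{u,k+1}(x) \sqsubseteq \phi(x)$.

Now fix $m$ such that
$|\Theta_{f_s(x)}(\phi(s \cdot x) \upharpoonright m)| \ge n$ for all
$s \in S$. By the induction hypothesis and the finiteness of $S$, all
but finitely many of the $u$ under consideration satisfy
$|\tau_{u,k}(s \cdot x)| \ge m$ for every $s \in S_u$. For these $u$,
the string $\phi(x) \upharpoonright n$ has a majority.
\end{proof}

Set $L_{u,k} = \{x \in X \mid |\tau_{u,k}(x)| \ge k\}$. For fixed $k$,
Lemma \ref{votes} shows that no point belongs to
$B \setminus (V_{u,k} \cup L_{u,k})$ for infinitely many $u$, so
\[
  \liminf_{u \to \infty} \mu(L_{u,k}) \ge 1 - 2\epsilon - 2^{-k}.
\]
A single oracle algorithm computes $\tau_{u,k}(x)$ from $h_u$, $k$, and
$x$, for almost every $x$. Up to a null set, $L_{u,k}$ is therefore a
union of cylinders that can be enumerated from $h_u$ and $k$, so
$\mathbf{h}$ can approximate its measure from below. Consequently, for
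all sufficiently large $k$, we can use $\mathbf{h}$ to find $u(k)$ with
$\mu(L_{u(k),k}) > 1 - 3\epsilon$.

Almost every $x$ belongs to only finitely many of the sets $V_{u(k),k}$.
The set of $x \in B$ belonging to infinitely many of the sets
$L_{u(k),k}$ has measure at least $1 - 5\epsilon$. If $x$ has both
properties, then $\phi(x)$ is the union of a tail of the sequence of
strings $\tau_{u(k),k}(x)$, which for almost every $x$ is computable
from $\mathbf{h} \oplus x$.
\end{proof}

So far, we can only pass between independent points. To connect specific
points, we travel through a random intermediate one, as in the
self-correction of programs \cite{BLR}.

\begin{proposition} \label{transfer}
There is a Borel set $C \subseteq X$ of measure at least
$1 - 28\epsilon$ such that $\phi(x') \leT \phi(x) \oplus x \oplus x'$
for all $x, x' \in C$.
\end{proposition}

\begin{proof}
By Propositions \ref{testing} and \ref{correcting} and Fubini's theorem,
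the Borel set
\[
  G = \{(x, z) \in X \times X \mid
  \phi(z) \leT \phi(x) \oplus x \oplus z\}
\]
has measure at least $1 - 7\epsilon$. Let $C$ be the set of points at
which both the vertical and the horizontal section of $G$ have measure
greater than $1/2$. Markov's inequality gives
$\mu(C) \ge 1 - 28\epsilon$.

If $x, x' \in C$, then the set of $z$ with $(x, z), (z, x') \in G$ has
positive measure. Every such $z$ satisfies
\[
  \phi(x') \leT \phi(z) \oplus z \oplus x'
  \leT \phi(x) \oplus x \oplus x' \oplus z,
\]
and Theorem \ref{sacks} removes $z$.
\end{proof}

We no longer keep $S$, $\epsilon$, and $\phi$ fixed.

\begin{theorem} \label{function}
Suppose that $\Gamma \acts (X, \mu)$ is a computable system with
spectral gap, $\alpha$ is closed, and $\phi \colon X \to \Cantor$ is
$\alpha$-invariant. Then there is a conull Borel set $C \subseteq X$
such that for all $x, x' \in C$, there exists $\beta < \alpha$ with
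$\phi(x') \leT \phi(x)^{(\beta)} \oplus x \oplus x'$.
\end{theorem}

\begin{proof}
Fix a sampler $S$. For each $n \ge 5$, Proposition \ref{jumping} gives
$\beta_n < \alpha$ such that $x \mapsto \phi(x)^{(\beta_n)}$ is
$(S, 2^{-n})$-invariant. Let $C_n$ be the set that Proposition
\ref{transfer} associates with this map. Then
$C = \bigcup_{m \ge 5} \bigcap_{n \ge m} C_n$ is conull, and any two of
its points lie in a common $C_n$.
\end{proof}

\part{Applications}

We first prove the non-reducibility results: those for the torus and for
jumps in \S\ref{torus}, those for abelian groups in \S\ref{groups}, and
the one for bases in \S\ref{bases}. The construction of reductions in
\S\ref{reductions} is independent of the previous part.

\section{The torus and the jump hierarchy} \label{torus}

The case $\alpha = 1$ of the following gives Theorem
\ref{intro:rigidity}.

\begin{theorem} \label{main}
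Suppose that $\alpha$ is closed and $\phi \colon \T^2 \to \Cantor$ is
countable-to-one and $\alpha$-invariant. Then there is a conull Borel
set $C \subseteq \T^2$ such that for all $x, x' \in C$, there exists
$\beta < \alpha$ with $x \leT \phi(x)^{(\beta)}$ and
$\phi(x') \leT \phi(x)^{(\beta)} \oplus x'$.
\end{theorem}

\begin{proof}
By Proposition \ref{examples}, Theorem \ref{function} applies. Intersect
the set that it provides with the one from Theorem \ref{point}, and use
the larger of the two ordinals.
\end{proof}

Similarly, the next result contains Theorem \ref{intro:torus}.

\begin{theorem} \label{nonreducible}
Suppose that $\alpha$ is closed and $A \subseteq \T^2$ is a Borel set of
positive measure. Then $\Etorus \upharpoonright A$ is not Borel
reducible to $\eqa$.
\end{theorem}

\begin{proof}
Suppose that $\phi$ is such a reduction. Composing it with a Borel map
that sends each point of the saturation of $A$ to an equivalent point of
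$A$, we can assume that $A$ is invariant, and hence conull. Set
$\phi(x) = x$ off $A$. Then $\phi$ is countable-to-one and
$\alpha$-invariant. Let $C$ be as in Theorem \ref{main}, and put
$t = (1/2, 0)$.

For almost every $x$, both $x$ and $x + t$ are in $A \cap C$. As these
points are Turing equivalent, we have $\phi(x) \eqa \phi(x + t)$, so
$\gamma \cdot x - x = t$ for some $\gamma \in \SL(\Z)$. But this
equation has no solutions when $\gamma$ is the identity, and otherwise
its solutions lie in a coset of a proper closed subgroup of $\T^2$,
which is null.
\end{proof}

\begin{proof}[Proof of Theorem \ref{intro:jumps}]
Theorem \ref{marks} gives $(1) \Rightarrow (2)$, and
$(2) \Rightarrow (3) \Rightarrow (4)$ is trivial. Additive
indecomposability implies that $\beta \cdot \omega \le \alpha$ for all
$\beta < \alpha$. So if (1) fails, then $\alpha$ is closed, and (4)
fails by Theorem \ref{nonreducible}.
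\end{proof}

\section{Abelian groups} \label{groups}

Set $K = \SL(\Z_2)$. Here one cannot recover $x$ from $\phi(x)$, since
$\phi$ can be composed with any right translation. However, this
symmetry also makes it unnecessary to know $x$. The idea of playing
right translations against the left action is familiar from
\cite{Ioana}.

\begin{proposition} \label{profinite}
Suppose that $\alpha$ is closed, $\phi \colon K \to \Cantor$ is
$\alpha$-invariant for $\SL(\Z) \acts K$, and $t \in K$ is computable.
Then $\phi(tx) \eqa \phi(x)$ for almost every $x \in K$.
\end{proposition}

\begin{proof}
For each $k \in K$, the map $z \mapsto \phi(zk)$ is $\alpha$-invariant.
As $tz \leT z$, Theorem \ref{function} shows that almost every $z$
satisfies
\[
  \exists \beta < \alpha \ \phi(tzk) \leT \phi(zk)^{(\beta)} \oplus z.
\]
This is a Borel condition on $(z, k)$, and $(z, k) \mapsto (z, zk)$
preserves the product measure. So for almost every $x$, there is a
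single $\beta < \alpha$ such that
$\phi(tx) \leT \phi(x)^{(\beta)} \oplus z$ for a set of $z$ of positive
measure. Theorem \ref{sacks} then gives
$\phi(tx) \leT \phi(x)^{(\beta)}$. For the other inequality, apply the
same argument to $t^{-1}$ at the point $tx$.
\end{proof}

Let $\cong_n$ denote isomorphism on the standard Borel space of rank $n$
subgroups of $\Q^n$. The groups used below come from the classical
Kurosh--Malcev construction (see \cite{ThomasTFA}).

\begin{theorem} \label{abelian}
Suppose that $\alpha$ is closed and $n \ge 2$. Then $\cong_n$ is not
measure reducible to $\eqa$.
\end{theorem}

\begin{proof}
For $x \in K$, define
\[
  H_x = x(\Q_2 \times \Z_2), \quad \ell_x = x(\Q_2 \times \{0\}),
  \quad \text{and} \quad A_x = \Z[1/2]^2 \cap H_x.
\]
Then $\Z^2 \subseteq A_x$, and $A_{\gamma x} = \gamma A_x$ for all
$\gamma \in \SL(\Z)$. Set $r = \sum_{j \in \N} 2^{j^2}$, which is a
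computable element of $\Z_2 \setminus \Q$, and
$t = \left(\begin{smallmatrix} 1 & r \\ 0 & 1 \end{smallmatrix}\right)$.

\begin{lemma} \label{distinct}
For almost every $x$, the groups $A_x$ and $A_{tx}$ are not isomorphic.
\end{lemma}

\begin{proof}
As $H_x$ is clopen in $\Q_2^2$, it is the closure of $A_x$. Moreover,
$\ell_x$ is the only one-dimensional subspace that it contains. An
isomorphism from $A_x$ to $A_{tx}$ extends to some
$g \in \mathrm{GL}_2(\Q)$, which therefore satisfies
$g \ell_x = t \ell_x$. Since $r \notin \Q$, the matrix $g^{-1} t$ is not
scalar, so it preserves at most two one-dimensional subspaces. This
leaves only countably many possibilities for $\ell_x$. Each occurs with
probability zero, because $K$ acts transitively on the infinite set of
such subspaces.
\end{proof}

Suppose that $\psi$ is a Borel map which reduces $\cong_n$ to $\eqa$ on
a set that is conull for the push-forward of Haar measure through
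$x \mapsto A_x \oplus \Q^{n-2}$. Then
$x \mapsto \psi(A_x \oplus \Q^{n-2})$ is $\alpha$-invariant, so
Proposition \ref{profinite} implies that
$A_x \oplus \Q^{n-2} \cong A_{tx} \oplus \Q^{n-2}$ for almost every $x$.
As $\Z[1/2]^2$ has no non-zero divisible subgroup, factoring out the
maximal divisible subgroups contradicts Lemma \ref{distinct}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{intro:groups}]
Theorem \ref{abelian} handles $n \ge 2$. Baer's classification shows
that $\cong_1$ is hyperfinite (see \cite{ThomasTFA}), and hyperfinite
relations are Borel reducible to all non-smooth countable Borel
equivalence relations \cite{DJK}, among them $\eqT$.
\end{proof}

\section{Bases} \label{bases}

For $t \in \T^2$, let $F_t$ be the restriction of $\eqT$ to
$\{y \in \Cantor \mid t \leT y\}$. It is weakly universal, as
$y \mapsto y \oplus t$ is an injective homomorphism from $\eqT$ to
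$F_t$.

\begin{proposition} \label{countably}
Suppose that $E$ is a countable Borel equivalence relation and there is
a countable-to-one Borel homomorphism $g$ from $\Etorus$ to $E$. Then
$E$ is measure reducible to $F_t$ for only countably many $t \in \T^2$.
\end{proposition}

\begin{proof}
The pullback $E' = (g \times g)^{-1}(E)$ is a countable Borel
equivalence relation on $\T^2$, and hence the union of the graphs of
Borel maps $\theta_i$, for $i \in \N$.

Suppose that $E$ is measure reducible to $F_t$. Using the push-forward
of Lebesgue measure through $g$, we obtain a conull Borel set on which
there is a Borel reduction $\phi$ of $E'$ to $F_t$. Set $\phi(x) = x$
off this set, so that $\phi$ is countable-to-one and $1$-invariant. By
Theorem \ref{main}, almost every $x$ satisfies
$x + t \leT x \oplus t \leT \phi(x)$, and hence
$\phi(x + t) \leT \phi(x)$. The reverse inequality follows in the same
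way, so $x \mathrel{E'} (x + t)$ almost everywhere.

It follows that for some $i$, the point $t$ is an atom of the
distribution of $\theta_i(x) - x$. Each of these distributions has only
countably many atoms.
\end{proof}

\begin{proof}[Proof of Theorem \ref{intro:bases}]
For each $t \in \T^2$, some member of the basis is measure reducible to
$F_t$. By Proposition \ref{countably}, each member serves only countably
many $t$.
\end{proof}

\section{Reductions} \label{reductions}

Finally, we consider an action with so many almost invariant sets that
they separate its orbits. It comes from the tower of graphs used by
Arzhantseva, Guentner, and \v{S}pakula \cite{AGS}, and the maps $W_n$
below encode their walls.

Let $\Gamma$ be the free group on $a$ and $b$. Set $\Gamma_0 = \Gamma$,
and let $\Gamma_{n+1}$ be generated by the squares of the elements of
$\Gamma_n$. These subgroups are normal and of finite index, and their
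intersection is trivial because $\Gamma$ is residually a finite
$2$-group. Thus $\Gamma$ acts freely by left translation on
$X = \varprojlim \Gamma / \Gamma_n$, preserving Haar measure. Let $R$ be
the orbit equivalence relation.

\begin{proposition} \label{walls}
There are finite sets $I_n$ and continuous maps $W_n$ from $X$ to the
subsets of $I_n$ such that the numbers
$d_n(x, y) = |W_n(x) \mathbin{\triangle} W_n(y)|$ are bounded in $n$ if
$x \mathrel{R} y$, and tend to infinity otherwise.
\end{proposition}

\begin{proof}
Consider the multigraph on $\Gamma / \Gamma_n$ with edge set
$I_n = (\Gamma / \Gamma_n) \times \{a, b\}$, in which $(v, c)$ joins $v$
to $cv$. Reading $\gamma \in \Gamma$ from right to left gives a walk
from the identity to $\gamma \Gamma_n$. Let $W_n(\gamma)$ be the set of
edges that it traverses an odd number of times. If
$\delta \in \Gamma_n$, then
$W_n(\gamma \delta) = W_n(\gamma) \mathbin{\triangle} W_n(\delta)$, so
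$W_n(\gamma \delta^2) = W_n(\gamma)$. Hence $W_n$ factors through
$\Gamma / \Gamma_{n+1}$, and so defines a continuous map on $X$.

Multiplying on the left by a generator or its inverse changes $W_n$ by
one edge, so $d_n(x, \gamma x)$ is at most the length of $\gamma$. On
the other hand, if the images of $x$ and $y$ in $\Gamma / \Gamma_n$ are
distinct, then they are the only vertices of odd degree in
$W_n(x) \mathbin{\triangle} W_n(y)$, so this set of edges contains a
path between them. Therefore $y$ agrees with $\gamma x$ in
$\Gamma / \Gamma_n$ for some $\gamma$ of length at most $d_n(x, y)$. If
$d_n(x, y)$ does not tend to infinity, then a single $\gamma$ works for
infinitely many $n$, in which case $y = \gamma x$.
\end{proof}

Let $\Ezero$ denote eventual equality on $\Cantor$, let $+$ denote
coordinatewise addition modulo two, and let $\lambda$ be the
coin-tossing measure. Following Jones and Schmidt \cite{JS}, we turn
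almost invariant sets into a homomorphism to $\Ezero$. We choose it at
random, and use its graph as a reduction.

\begin{theorem} \label{positive}
Suppose that $F$ is a countable Borel equivalence relation and there is
a countable-to-one Borel homomorphism from $R \times \Ezero$ to $F$.
Then $R$ is measure reducible to $F$.
\end{theorem}

\begin{proof}
Replacing $F$ with its pullback, we can assume that it is a relation on
$X \times \Cantor$ containing $R \times \Ezero$. Write it as the union
of the graphs of Borel maps $(\xi_i, \zeta_i)$, for $i \in \N$, where
$\xi_i$ takes values in $X$ and $\zeta_i$ takes values in $\Cantor$.

Fix a Borel probability measure $\mu$ on $X$. By Proposition
\ref{walls}, for each $k \in \N$ there exists $n_k$ such that
\[
  \{(x, z) \mid \exists i \le k \ (\xi_i(x, z) \notin \Gamma x
  \text{ and } d_{n_k}(x, \xi_i(x, z)) < 2^k)\}
\]
has $(\mu \times \lambda)$-measure at most $2^{-k}$. Call $(x, z)$
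\emph{typical} if it is in only finitely many of these sets, as is
almost every pair.

Let $J = (J_k)_{k \in \N}$ be a random sequence in which each element of
$I_{n_k}$ is placed in $J_k$ with probability $2^{-k-1}$, all choices
being independent. Define $\pi_J \colon X \to \Cantor$ by
\[
  \pi_J(x)(k) = |J_k \cap W_{n_k}(x)| \bmod 2.
\]

\begin{lemma} \label{random}
Suppose that $x, y \in X$.
\begin{enumerate}
\item If $x \mathrel{R} y$, then almost surely
$\pi_J(x) \mathrel{\Ezero} \pi_J(y)$.
\item If $d_{n_k}(x, y) \ge 2^k$ for all sufficiently large $k$, then
the distribution of $\pi_J(x) + \pi_J(y)$ has no atoms.
\end{enumerate}
\end{lemma}

\begin{proof}
The digits of $\pi_J(x) + \pi_J(y)$ are independent, and the $k$th is
equal to one with probability $(1 - (1 - 2^{-k})^d)/2$, where
$d = d_{n_k}(x, y)$. This is at most $2^{-k-1} d$, so (1) follows from
the Borel--Cantelli lemma. It lies in $[1/4, 1/2]$ when $d \ge 2^k$,
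which gives (2).
\end{proof}

For $c \in \Cantor$, define $\phi_{c,J}(x) = (x, c + \pi_J(x))$. Let
$C_{c,J}$ be the set of $x \in X$ such that, writing
$z = c + \pi_J(x)$, we have:
\begin{enumerate}
\item[(a)] $\pi_J(x) \mathrel{\Ezero} \pi_J(\gamma x)$ for all
$\gamma \in \Gamma$.
\item[(b)] $\pi_J(x) + \pi_J(\xi_i(x, z)) \neq z + \zeta_i(x, z)$ for
all $i$ with $\xi_i(x, z) \notin \Gamma x$.
\end{enumerate}
These conditions are Borel in $(x, c, J)$. Choose $x$, $c$, and $J$
independently, the first two according to $\mu$ and $\lambda$. By the
translation invariance of $\lambda$, the triple $(x, z, J)$ has the same
distribution as $(x, c, J)$. For each fixed typical $(x, z)$, Lemma
\ref{random} shows that (a) and (b) hold for almost every $J$. Fubini's
theorem therefore yields $c$ and $J$ such that $\mu(C_{c,J}) = 1$.

Suppose that $x, y \in C_{c,J}$, and put $z = c + \pi_J(x)$. If
$x \mathrel{R} y$, then $\phi_{c,J}(x) \mathrel{F} \phi_{c,J}(y)$ by
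(a). Conversely, if $\phi_{c,J}(x) \mathrel{F} \phi_{c,J}(y)$, then
there exists $i$ with $\xi_i(x, z) = y$ and
$\zeta_i(x, z) = c + \pi_J(y)$. Hence
$z + \zeta_i(x, z) = \pi_J(x) + \pi_J(y)$, and (b) forces
$y \in \Gamma x$. So $\phi_{c,J}$ reduces $R$ to $F$ on $C_{c,J}$.
\end{proof}

Theorem \ref{intro:positive} follows, since every weakly universal $F$
satisfies the hypothesis of Theorem \ref{positive}. Taking $F$ to be
$\eqT$, we obtain an invariant Borel set of full Haar measure on which
$R$ is Borel reducible to Turing equivalence. By Proposition \ref{free},
the restriction of $R$ to this set is treeable and not hyperfinite.

\end{document}
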